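\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
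\DeclareMathOperator{\Lie}{Lie}

\title[Very ampleness on abelian varieties]{Very ampleness and basepoint-freeness thresholds on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an ample line bundle $L$ on a complex abelian variety is very ample if $(L^{\dim Z}.Z)>(\dim Z+1)^{\dim Z}$ for every nonzero abelian subvariety $Z$. This criterion contains the theorem of Lefschetz, and it extends Reider's criterion for abelian surfaces to all dimensions. The same method gives the upper bound for the basepoint-freeness threshold proposed by Caucci, which Ito established for threefolds, in every dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

All varieties are defined over $\C$. Let $(X,l)$ be a polarized abelian variety and let $L$ represent $l$. The \emph{basepoint-freeness threshold} $\beta(l)$ of Jiang and Pareschi \cite{JP} is less than $1$ exactly when $L$ is basepoint free, and $L$ has property $(N_p)$ as soon as $\beta(l)<1/(p+2)$ by a theorem of Caucci \cite{Ca}. Refining a question of Ito \cite{Ito18} and a conjecture of Lozovanu \cite{Lo} on syzygies, Caucci proposes to bound $\beta(l)$ by the degrees of abelian subvarieties.

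\begin{ques}[\cite{Ca}]\label{ques}
Let $t>0$ be rational and set $B=tl$. Suppose that $(B^{d}.Z)>d^{d}$ for every abelian subvariety $Z\subset X$ of dimension $d\geq1$. Is $\beta(l)<t$?
\end{ques}

Ito \cite{Ito} answers this affirmatively for threefolds. Jiang \cite{Ji} obtains the corresponding statement in all dimensions with $(2d)^d$ in place of $d^d$.

The analogous problem for very ampleness is older. The theorem of Lefschetz treats $L=kL_0$ with $k\geq3$. For primitive $L$ on an abelian surface, Reider's theorem \cite{Re} gives a complete answer: $L$ is very ample if and only if $(L^2)>9$ and $(L.C)>2$ for all elliptic curves $C$ (see also \cite{Ra}, \cite[Section 10.4]{BL}). In higher dimensions there are results for \emph{general} polarized abelian varieties \cite{DHS}, \cite{Ba}. For an arbitrary one, the available route is the inequality $\beta(l)<1/2$. It leads to the bound $(4d)^d$ through \cite{Ji}, and an affirmative answer to Question \ref{ques} only lowers this to $(2d)^d$.

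Fujita's conjecture \cite{Fu} suggests a much smaller gap: passing from freeness to very ampleness should change $d$ into $d+1$. For adjoint bundles on arbitrary varieties, a linear bound for freeness and then the conjectured one have recently been obtained in \cite{Ha} and \cite{OAI}, whereas the separation of tangent vectors remains open. Our main result shows that $d+1$ does work on abelian varieties, and that only abelian subvarieties have to be tested. The property IT(0) is recalled in Section \ref{sec_prelim}.

\begin{thm}\label{main_thm}
Let $B$ be an ample $\Q$-divisor class on an abelian variety $X$. Assume that
\[
(B^{d}.Z)>(d+1)^{d}
\]
for every abelian subvariety $Z\subset X$ of dimension $d\geq1$. Then $\cali_p\cali_q\langle B\rangle$ is IT(0) for all points $p,q\in X$, distinct or not.
\end{thm}

\begin{cor}\label{cor_va}
An ample line bundle $L$ on an abelian variety $X$ is very ample if $(L^{d}.Z)>(d+1)^{d}$ for every abelian subvariety $Z\subset X$ of dimension $d\geq1$. In particular, $L$ is very ample if $h^0(Z,L|_Z)\geq e^{\dim Z}$ for all such $Z$, where $e=2.718\ldots$.
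\end{cor}

Since $3>e$, this contains the theorem of Lefschetz. The example of twice a principal polarization shows that $e$ cannot be replaced by $2$. For a simple abelian variety the hypothesis is a single inequality for $h^0(L)$. The bounds for $d=1,2$ are those of Reider and are necessary; we do not claim optimality for $d\geq3$. For threefolds we get the counterpart of Ito's freeness criterion \cite[Corollary 1.4]{Ito}.

\begin{cor}\label{cor_3}
Let $L$ be an ample line bundle on an abelian threefold with $h^0(L)\geq11$. Then $L$ is very ample if and only if $(L^2.S)\geq10$ for all abelian surfaces $S$ and $(L.C)\geq3$ for all elliptic curves $C$ in it.
\end{cor}

One additional application of H\"older's inequality settles Question \ref{ques}.

\begin{thm}\label{thm_bpf}
Question \ref{ques} has an affirmative answer in every dimension. Consequently, $L$ satisfies $(N_p)$ if $(L^d.Z)>((p+2)d)^d$ for every abelian subvariety $Z$ of dimension $d\geq1$.
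\end{thm}

We do not cut down log canonical centers. We use the basis type divisors of \cite{FO}, \cite{BJ}, together with the observation of Abban and Zhuang \cite{AZ} that one basis can be adapted to two valuations. It allows us to create singularities at two points for the price of one. This does not apply directly to a tangent vector, because the basis degenerates when the two points collide. We therefore rescale theta functions by an optimally chosen system of weights. The limit is a translation invariant space of polynomials, to which we apply the two-point construction. In the limit, translation invariance turns separation of points into separation of tangent vectors. Finally we carry the result back to $X$ by the peak section method of \cite{Ti}, \cite{DS}.

Three further ideas are borrowed. The intersection property of extremal centers in Section \ref{sec_linear} is due to Zhuang \cite{Zh}. The differentiation of a family of sections in Section \ref{sec_theta} goes back to \cite{EKL}, \cite{Na}. The final induction on abelian subvarieties follows \cite[Section 6]{Ito}. The results of \cite{Ha}, \cite{OAI} are not used.

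Section \ref{sec_prelim} collects the facts that we quote. Sections \ref{sec_linear} and \ref{sec_L2} deal with translation invariant spaces of polynomials. Section \ref{sec_theta} attaches such a space to a polarization, and Section \ref{sec_ext} uses it to extend sections from the fibers of a quotient of $X$. The results above are proved in Section \ref{sec_proof}.

\section{Preliminaries}\label{sec_prelim}

\subsection{$\Q$-twisted sheaves}
Let $X$ be an abelian variety and $B=\frac ab l$, where $l$ is a polarization and $a,b$ are positive integers. Write $\mu_b$ for multiplication by $b$. For a coherent sheaf $\calf$, the $\Q$-twisted sheaf $\calf\langle B\rangle$ is \emph{IT(0)} if $H^i(\mu_b^*\calf\otimes L')=0$ for all $i>0$ and all line bundles $L'$ of class $\mu_b^*B=ab\,l$.

This property is preserved by extensions and by translations. For a sheaf on an abelian subvariety $Y$, it can be tested on $Y$ with the class $B|_Y$ \cite[Lemma 2.8]{Ito}. It holds for $\calo_Y$ and for sheaves of finite length. Moreover, $\beta(l)<t$ if and only if $\cali_o\langle tl\rangle$ is IT(0) \cite[Lemma 3.3]{Ca}.

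\subsection{Singularities of ideals}
A \emph{divisorial valuation} over a smooth variety is a positive multiple of the order of vanishing along a prime divisor on a proper birational model. Its log discrepancy is denoted by $A(w)$. For an ideal $\fb$ and $c>0$, the pair defined by $\fb^c$ is lc if $c\,w(\fb)\leq A(w)$ for all $w$, and klt if all these inequalities are strict. In the lc case, the valuations giving equality are the lc places, and their centers are the lc centers. If $b_1,\dots,b_r$ generate $\fb$, the klt condition is equivalent to the local integrability of $(\sum|b_k|^2)^{-c}$.

\begin{thm}\label{thm_lc}
\begin{enumerate}
\item {\rm(\cite[Proposition 1.5]{Ka})} For an lc pair on a smooth variety, each irreducible component of the intersection of two lc centers is an lc center.
\item {\rm(\cite[Section 9.5.D]{La}, \cite{DK})} In an algebraic family of ideals, the log canonical threshold at a given point takes finitely many values and is lower semicontinuous in the Zariski topology. In a holomorphic family it is lower semicontinuous in the usual topology.
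\end{enumerate}
\end{thm}

\subsection{$L^2$ estimates}
Curvature forms are normalized so that a metric $e^{-\varphi}$ has curvature $\ddb\varphi$. A quasi-plurisubharmonic function $\Phi$ is \emph{$\alpha$-psh} if $\alpha+\ddb\Phi\geq0$. The class of $\alpha$-psh functions is closed under $(\Phi_1,\Phi_2)\mapsto\log(e^{\Phi_1}+e^{\Phi_2})$. We use the H\"ormander--Demailly theorem in the following form, where the canonical bundle has been trivialized.

\begin{thm}[{\cite[Th\'eor\`eme 5.1]{De}}]\label{thm_L2}
Let $X$ be an abelian variety or $\C^n$, with Haar measure. Let $L$ be a Hermitian line bundle on $X$ with curvature $\alpha$, and let $\Phi$ be a quasi-psh function with $\alpha+\ddb\Phi\geq\omega'$ for a K\"ahler form $\omega'$. For every compactly supported smooth section $\tilde s$ of $L$ there is a holomorphic section $s$ with
\[
\int_X|s-\tilde s|^2e^{-\Phi}\leq\int_X|\bar\partial\tilde s|^2_{\omega'}e^{-\Phi}.
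\]
\end{thm}

\section{Linear valuations and translation invariant spaces}\label{sec_linear}

In this section $T$ is a complex vector space of dimension $n\geq1$, $F$ is a field containing $\C$, and $E$ is an $F$-vector space. We write $E[[T]]$ and $E[T]=E\otimes_\C\C[T]$ for the formal power series and the polynomials on $T$ with coefficients in $E$. All coordinates and valuations are defined over $\C$.

A basis of a filtered finite-dimensional vector space is \emph{adapted} if each step of the filtration is spanned by a subset of the basis. Any two filtrations have a common adapted basis \cite[Lemma 3.1]{AZ}.

\begin{defn}
A \emph{linear valuation} $v$ is given by linear coordinates $z_1,\dots,z_n$ on $T$ and real weights $c_1,\dots,c_n\geq0$, through
\[
v\Big(\sum e_\beta z^\beta\Big)=\min\{\langle c,\beta\rangle\mid e_\beta\neq0\}.
\]
We put $A(v)=\sum c_i$. For an $F$-subspace $V\subset E[[T]]$ of finite dimension $N\geq 1$, we set
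\[
S_V(v)=\max\sum_{j=1}^Nv(f_j),\qquad \sigma(V)=\sup_{v\neq0\text{ linear}}\frac{S_V(v)}{A(v)},
\]
where $f_1,\dots,f_N$ runs over the bases of $V$. The maximum is attained by the bases adapted to $v$.
\end{defn}

A linear valuation depends only on the filtration that it induces on $T^*$, and any adapted basis of $T^*$ can serve as coordinates. Hence two linear valuations $v,w$ can be written in common coordinates. Adding the weights then gives a linear valuation $v+w$ with $(v+w)(f)\geq v(f)+w(f)$.

Suppose that the weights are integers and that coordinates are fixed. We write $t\cdot z=(t^{c_1}z_1,\dots,t^{c_n}z_n)$, and the words \emph{homogeneous} and \emph{graded} refer to this action of $\C^\times$. The lowest homogeneous part of $f$ is denoted by $\ini f$, and $\ini V$ is the span of all $\ini f$ with $f\in V$. A basis of $V$ is adapted to $v$ if and only if its initial forms are a basis of $\ini V$.

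\begin{lem}\label{lem_max}
The supremum $\sigma=\sigma(V)$ is attained by a linear valuation $v$ with coprime integer weights. For such $v$, and for any coordinates defining it, we have
\[
S_{\ini V}(v)=\sigma A(v)\quad\text{and}\quad\sigma(\ini V)=\sigma.
\]
\end{lem}

\begin{proof}
Fix an $F$-basis of $E$. The Pl\"ucker coordinates of $V$ are indexed by $N$-tuples $(e_jz^{\beta_j})_j$, with each $e_j$ in this basis. Then $S_V(v)$ is the minimum of $\langle c,\beta_1+\dots+\beta_N\rangle$ over the nonzero Pl\"ucker coordinates. Indeed, expanding a nonzero minor gives one inequality. For the other, take an adapted basis and choose, in each degree, a nonzero minor of its initial forms of that degree.

The nonvanishing of a Pl\"ucker coordinate is an open condition on the coordinates $z$. So $S_V$ is an upper semicontinuous function of $(z,c)$. We may take $z$ orthonormal for a fixed Hermitian metric and $\sum c_i=1$. These parameters form a compact set, so the supremum is attained. For fixed $z$, Dickson's lemma shows that $S_V$ is the minimum of finitely many integral linear forms in $c$. Thus it is maximized at a rational point of the simplex, and we rescale.

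Clearly $S_{\ini V}(v)=S_V(v)$. Let $w$ be a linear valuation, and let $P_1,\dots,P_N$ be a basis of $\ini V$ adapted to $v$ and $w$. Choose $f_j\in V$ with $\ini f_j=\ini P_j$. These form a basis of $V$, and $v(f_j-P_j)\geq v(P_j)+1$. For small $\ep>0$ it follows that $(v+\ep w)(f_j)\geq v(P_j)+\ep w(P_j)$. Hence
\[
\sigma\,(A(v)+\ep A(w))\geq S_V(v+\ep w)\geq\sigma A(v)+\ep S_{\ini V}(w),
\]
that is, $S_{\ini V}(w)\leq\sigma A(w)$.
\end{proof}

Now let $V\subset E[T]$. For $f\in E[T]$, let $C(f)$ be the smallest subspace of $\C[T]$ such that $f\in E\otimes C(f)$. The space
\[
Q=Q(V)=\sum_{f\in V}C(f)\subset\C[T]
\]
has finite dimension, since it is enough to sum over an $F$-basis. For a divisorial valuation $w$ over $T$, let $w(f)$ be the minimum of $w$ on $C(f)$. This defines a filtration of $V$ by $F$-subspaces, and we define $S_V(w)$ as before. The \emph{basis ideal} of a basis $f_1,\dots,f_N$ is the product $\fb=\prod_j(C(f_j))\subset\C[T]$ of the ideals generated by the $C(f_j)$. It satisfies $w(\fb)\leq S_V(w)$, with equality if the basis is adapted to $w$.

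The space $V$ is invariant under translations by $T$ if and only if it is closed under all $\partial/\partial z_i$. For such spaces, linear valuations control all the others.

\begin{prop}\label{prop_linear}
Let $V\subset E[T]$ be translation invariant. Then $S_V(w)\leq\sigma(V)A(w)$ for every divisorial valuation $w$ over $T$. In particular, $\fb^c$ is klt for every basis ideal $\fb$ and every $c>0$ with $c\,\sigma(V)<1$.
\end{prop}

\begin{proof}
We use induction on $n$. Let $\rho(V)$ be the supremum of $S_V(w)/A(w)$ over divisorial valuations. By translation invariance we may consider only those whose center contains $0$. Thus $\rho(V)$ is the supremum of $1/\lct_0(\fb)$ over all basis ideals. These ideals are generated in bounded degree, so the supremum is attained by Theorem \ref{thm_lc} (2). Put $\sigma=\sigma(V)$ and suppose that $\rho(V)>\sigma$.

\smallskip
\noindent\textbf{Step 1. We may assume that $V$ is graded.}
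Take $v$ as in Lemma \ref{lem_max}. The space $\ini V$ is again closed under differentiation. Let $w$ attain $\rho(V)$, with center containing $0$, and let $(f_j)$ be a basis adapted to $v$ and $w$. The polynomials $t^{-v(f_j)}f_j(t\cdot z)$ define a family of ideals $\fb_t$, $t\in\C$. For $t\neq0$ we have $\lct_0(\fb_t)=1/\rho(V)$, and $\fb_0$ is a basis ideal of $\ini V$. Semicontinuity gives $\rho(\ini V)\geq\rho(V)$. So we may replace $V$ by $\ini V$. Now $V$ is graded, $S_V(v)=\sigma A(v)$, and $\rho:=\rho(V)>\sigma=\sigma(V)$.

\smallskip
\noindent\textbf{Step 2. Extremal centers.}
Call a divisorial valuation $w$, and its center, \emph{extremal} if $S_V(w)=\rho A(w)$. For each basis ideal, $\fb^{1/\rho}$ is lc and its lc places are extremal. Conversely, two extremal valuations are lc places of the same $\fb^{1/\rho}$, because they have a common adapted basis. By Theorem \ref{thm_lc} (1), the components of the intersection of two extremal centers are extremal.

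Take an extremal center $U$ of minimal dimension, translated so that $0\in U$. For $a\in U$ the extremal center $U-a$ meets $U$, and hence equals $U$. Therefore $U$ is a closed subgroup of $T$, that is, a proper linear subspace. Let $w_0$ be an extremal valuation with center $U$.

\smallskip
\noindent\textbf{Step 3. A projective parameter space.}
Let $\mathcal P$ be the set of tuples $C=(C_1,\dots,C_N)$ of subspaces of $Q$ with
\[
\dim_F\big(V\cap(E\otimes C_j)\big)\geq j\qquad(1\leq j\leq N).
\]
These are rank conditions. Expanding the minors in a $\C$-basis of $F$, we see that $\mathcal P$ is closed in a finite union of products of complex Grassmannians. Both $T$ and $\C^\times$ act on it. Put $\fb(C)=\prod_j(C_j)$.

Let $\lambda_1\geq\dots\geq\lambda_N$ be the values of a valuation $w$ on an adapted basis of $V$. The defining condition gives $w(C_j)\leq\lambda_j$. Hence $w(\fb(C))\leq S_V(w)$, with equality for $C_j=\{h\in Q\mid w(h)\geq\lambda_j\}$. We now distinguish two cases.

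\smallskip
\noindent\textbf{Case 1: $U\neq0$.}
Consider the set of $C\in\mathcal P$ such that $\fb(C)^{1/\rho}$ is klt at no point of $U$. It is closed and $U$-invariant, and it is nonempty because of $w_0$. By Borel's fixed point theorem it contains a $U$-fixed point $C$. The $U$-invariant ideals $(C_j)$ are extended from ideals $\fc_j\subset\C[T/U]$. So there is a divisorial valuation $\bar w$ over $T/U$ with $\sum_j\bar w(\fc_j)\geq\rho A(\bar w)$.

Choose a complement of $U$ and regard $V$ as a translation invariant subspace of $E'[T/U]$, where $E'=E[U]$. Since $\dim_F(V\cap(E'\otimes\fc_j))\geq j$, we obtain $S_V(\bar w)\geq\rho A(\bar w)$. On the other hand, linear valuations on $T/U$ are linear valuations on $T$, with the same values of $S_V$ and $A$. As $1\leq\dim T/U<n$, the induction hypothesis gives $S_V(\bar w)\leq\sigma A(\bar w)$. This is a contradiction.

\smallskip
\noindent\textbf{Case 2: $U=0$.}
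This is the only case when $n=1$. Let $\fm$ be the ideal of $0$ and put $a=A(w_0)/w_0(\fm)$. Consider the set of $C\in\mathcal P$ such that $\fb(C)^{(1-\ep)/\rho}\fm^{\ep a}$ fails to be klt at $0$ for every rational $0<\ep<1$. It is closed, nonempty and $\C^\times$-invariant, so it contains a fixed point $C$. On an equivariant log resolution of $\fb(C)\fm$, some invariant prime divisor gives a valuation $w$ with
\[
A(w)\leq\frac{1-\ep}{\rho}\,w(\fb(C))+\ep a\,w(\fm)
\]
for arbitrarily small $\ep$. Since $w(\fb(C))\leq S_V(w)\leq\rho A(w)$, the valuation $w$ is extremal and $w(\fm)>0$.

For a small rational number $s>0$, let $w'$ be the invariant valuation with $w'(h)=w(h)-s\deg h$ for homogeneous $h$. It is still divisorial and centered at $0$, and
\[
A(w')=A(w)-sA(v).
\]
To see this, write $\C(T)=K(y)$, where $K$ is the field of invariants and $y$ is a Laurent monomial of degree $1$. The valuations $w$ and $w'$ are Gauss extensions of the same valuation of $K$, with $w'(y)=w(y)-s$. The formula follows because $dz_1\wedge\dots\wedge dz_n=y^{A(v)}\,\Omega\wedge dy/y$ for a form $\Omega$ defined over $K$.

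Since $V$ is graded and $w$ is invariant, $V$ has a homogeneous basis adapted to $w$. Using this basis we find
\[
S_V(w')\geq S_V(w)-sS_V(v)=\rho A(w)-s\sigma A(v)>\rho A(w'),
\]
contrary to the definition of $\rho$.
\end{proof}

\section{Square integrable functions}\label{sec_L2}

In this section we consider the following situation.
\begin{itemize}
\item[$(*)$] $V\subset E[T]$ is translation invariant of dimension $N$. It is graded for a linear valuation $v$ with positive integer weights, and $S_V(v)=\sigma A$, where $\sigma=\sigma(V)>0$ and $A=A(v)$.
\end{itemize}
Put $\varrho(z)=\max_i|z_i|^{1/c_i}$. Near $0$ we have $|z|=O(\varrho)$, and $h=O(\varrho^{v(h)})$ for holomorphic $h$. The volume of $\{\varrho\leq r\}$ is proportional to $r^{2A}$. Hence
\begin{equation}\label{eq_nonint}
\varrho^{-2A}\text{ is not integrable near }0.
\end{equation}

The space $Q=Q(V)$ is graded and translation invariant, so it contains $1$. Let $q=\sum|h_k|^2$ for a basis $(h_k)$ of $Q$. This function is bounded below by a positive constant. For $\tau,\eta>0$, let $\calh(\tau,\eta)$ be the space of entire functions $f$ on $T$ with
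\[
\int_T|f|^2q^{-\tau}(1+|z|^2)^{-\eta}<\infty.
\]
A translation changes $q$ and $1+|z|^2$ only by factors which are bounded above and below by positive constants. So $\calh(\tau,\eta)$ is translation invariant. Averaging over the unit circle in $\C^\times$ shows that it also contains the homogeneous parts of its elements.

\begin{prop}\label{prop_jets}
Assume $(*)$ and put $\tau=N/\sigma$. For every $\eta>0$ the following hold.
\begin{enumerate}
\item The map $\calh(\tau,\eta)\to\calo_{T,0}/\fm^2$ is surjective.
\item The constant function $1$ belongs to $\calh\big(\frac{n}{n+1}\tau,\eta\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $0\neq\xi\in T$. We first find $f\in\calh(\tau,\eta)$ with $f(0)=1$ and $f(\xi)=0$.

Let $v_\xi$ be the translate of $v$ centered at $\xi$. By invariance, $S_V(v_\xi)=\sigma A$. Take a basis of $V$ adapted to $v$ and $v_\xi$. Its basis ideal has generators $b_k$ which are products of $N$ elements of $Q$, and $v(b_k),v_\xi(b_k)\geq\sigma A$. Put $\psi=\frac1\sigma\log\sum|b_k|^2$ and, for small $\ep>0$,
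\[
\Psi=(1-\ep)\psi+\ep A\log\big(|z|^2|z-\xi|^2\big)+\ep\log(1+|z|^2).
\]
This function has three properties.
\begin{itemize}
\item $e^{-\Psi}$ is locally integrable outside $\{0,\xi\}$, by Proposition \ref{prop_linear}.
\item $e^{-\Psi}$ is not integrable near $0$ or near $\xi$, by \eqref{eq_nonint}.
\item $\Psi\leq\tau\log q+\eta\log(1+|z|^2)+O(1)$ on $T$ if $(2A+1)\ep\leq\eta$.
\end{itemize}
Apply Theorem \ref{thm_L2} with $\omega'=\ep\,\ddb\log(1+|z|^2)$ to a cutoff function which equals $1$ near $0$ and $0$ near $\xi$. The resulting entire function $f$ is as required.

If the map in (1) is not surjective, there is $(a,\xi)\neq(0,0)$ in $\C\times T$ such that $\partial_\xi f(0)=af(0)$ for all $f\in\calh(\tau,\eta)$. By translation invariance, $\partial_\xi f=af$ holds identically for all these $f$. If $\xi=0$, this forces $\calh(\tau,\eta)=0$. If $\xi\neq0$, it forces $f(\xi)=e^af(0)$. Both contradict what we have just proved.

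(2) By (1), after taking homogeneous parts, $\calh(\tau,\eta)$ contains $1$ and homogeneous polynomials $G_i$ of degree $c_i$ with linear part $z_i$. The difference $G_i-z_i$ involves only variables of weight less than $c_i$. Hence $G=(G_1,\dots,G_n)$ is a polynomial automorphism with Jacobian $1$. Writing $d\nu$ for $(1+|z|^2)^{-\eta}$ times Lebesgue measure, we have
\[
\int q^{-\frac{n}{n+1}\tau}d\nu\leq\Big(\int(1+|G|^2)\,q^{-\tau}d\nu\Big)^{\frac n{n+1}}\Big(\int(1+|G|^2)^{-n}d\nu\Big)^{\frac1{n+1}}
\]
by H\"older's inequality. The first integral on the right is finite by the choice of $G$. The second is finite as well: use $G$ as coordinates, and note that $(1+|z|^2)^{\eta}$ dominates a positive power of $1+|G|^2$.
\end{proof}

\section{A degeneration of theta functions}\label{sec_theta}

Let $X=T/\Lambda$ be an abelian variety of dimension $g\geq1$ and let $B$ be an ample $\Q$-divisor class. For a sufficiently divisible $m$, choose a line bundle $M$ of class $mB$. Let $\theta_1,\dots,\theta_N$ be a basis of $H^0(X,M)$, regarded as theta functions on $T$. Here $N=m^g(B^g)/g!$.

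Let $F$ be the field of fractions of the ring of entire functions of a variable $x\in T$. We consider the $N$-dimensional $F$-vector space
\[
W=\Big\{s(x;z)=\sum_ja_j(x)\,\theta_j(x+z)\ \Big|\ a_j\in F\Big\}\subset F[[T]],
\]
where $s$ is expanded in powers of $z$. After multiplying $s$ by a nonzero element of $F$ we may assume that the $a_j$ are entire, and we do so whenever we specialize $x$. Then $s_x=s(x;\cdot)$ is a section of a translate of $M$ for each $x\in T$. For a linear valuation $v$, we have $v(s)\geq\lambda$ if and only if $v(s_x)\geq\lambda$ for all $x$.

Put $\sigma=\sigma(W)$ and $\tau=N/\sigma$.

\begin{lem}\label{lem_count}
As $m\to\infty$, we have $\displaystyle\limsup\tau m\leq\frac{g+1}{(B^g)^{1/g}}$.
\end{lem}

\begin{proof}
Let $\ord$ be the linear valuation with all weights $1$. The condition $\ord(s)\geq k$ amounts to $\binom{k+g-1}{g}$ linear conditions on $s$. Therefore
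\[
g\sigma\geq S_W(\ord)\geq\sum_{k\geq1}\max\Big\{N-\binom{k+g-1}{g},0\Big\}=(1+o(1))\frac{g}{g+1}N(g!N)^{1/g}.
\]
It remains to note that $(g!N)^{1/g}=m(B^g)^{1/g}$.
\end{proof}

Fix a large $m$, so that $\sigma>0$, and let $v$ be given by Lemma \ref{lem_max} for $W$. Let $U\subsetneq T$ be the common kernel of the coordinates of positive weight.

\begin{lem}\label{lem_alg}
The subspace $U$ is the Lie algebra of an abelian subvariety $Y\subsetneq X$.
\end{lem}

\begin{proof}
The Zariski closure $Y$ of the image of $U$ is an abelian subvariety. Put $U'=\Lie Y\supset U$. Choose coordinates defining $v$ in which $U'=\{z_i=0\mid i\in I\}$ for a set of indices $I$. Let $v'$ have the weights $c_i$ for $i\in I$ and $0$ for $i\notin I$.

We claim that $v'(s)\geq v(s)$ for every theta function $s$. We must show that $\partial^\beta s$ vanishes on $U'$ whenever $\beta$ is supported in $I$ and $\langle c,\beta\rangle<v(s)$. By induction on $|\beta|$, the derivatives $\partial^{\beta'}s$ with $\beta'\leq\beta$, $\beta'\neq\beta$, vanish on $U'$. Differentiating the functional equation of $s$, we see that $\partial^\beta s|_{U'}$ is then a section of a line bundle on $Y$. It vanishes on $U$ because $\langle c,\beta\rangle<v(s)$. By Zariski density it is zero, which proves the claim.

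It follows that $\sigma A(v')\geq S_W(v')\geq S_W(v)=\sigma A(v)$. So $c_i=0$ for all $i\notin I$, and $U'=U$.
\end{proof}

Let $\pi:X\to X/Y$ be the quotient map and put $n=\dim X/Y$. Let $\omega$ be the invariant K\"ahler form such that line bundles of class $mB$ have metrics of curvature $m\omega$; we always use these metrics. We identify $T/U$ with the orthogonal complement $U^\perp$ for $\omega$. From now on we write points of $T=U\oplus U^\perp$ as $(u,z)$, where $z_1,\dots,z_n$ are the coordinates of positive weight.

\begin{prop}\label{prop_model}
Put $E=F[[U]]$. The space $V=\ini W\subset E[T/U]$ satisfies $(*)$ with the valuation $v$ and the constant $\sigma$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_max}, only the translation invariance has to be checked. Let $\partial/\partial x_i$ be the derivative with respect to $x$ in the direction of $\partial/\partial z_i$. The operator $\nabla_i=\partial/\partial x_i-\partial/\partial z_i$ replaces each $a_j$ by $\partial a_j/\partial x_i$, so it preserves $W$.

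Let $s\in W$ and $\lambda=v(s)$. We have $v(\partial s/\partial x_i)\geq\lambda>\lambda-c_i$. Hence $v(\nabla_is)\geq\lambda-c_i$, and the homogeneous part of $\nabla_is$ of degree $\lambda-c_i$ is $-\partial(\ini s)/\partial z_i$. This derivative therefore lies in $V$.
\end{proof}

Elements of $W$ give weights on $X$ in the following way. For $s\in W$ and a finite set $K\subset T$, define
\[
\|s\|^2(p)=\sum_{x\in K}\ \max_{y\in Y}|s_x(p+y)|^2\qquad(p\in X).
\]
This function is continuous and descends to $X/Y$. Its logarithm is $m\omega$-psh unless it is identically $-\infty$, since the same holds for each $\log|s_x(\cdot+y)|^2$.

Let $s_1,\dots,s_N$ be a basis of $W$ adapted to $v$, and put $P_j=\ini s_j$. The coefficients of $P_j(x;u,z)$, as a polynomial in $z$, are entire functions of $(x,u)$. So there are finitely many points $(x_k,u_k)$ such that
\begin{equation}\label{eq_span}
C(P_j)\text{ is spanned by the polynomials }P_j(x_k;u_k,\cdot)\text{ for each }j.
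\end{equation}
Whenever such a basis is given, we take $K=\{x_k\}$. The functions $t^{-v(s_j)}s_j(x;u,t\cdot z)$ are holomorphic in $(t,u,z)$ and equal $P_j$ at $t=0$. The maximum over $Y$ can be taken over a compact subset of $U$ containing the $u_k$. Regarding $z$ as local coordinates of $X/Y$ at $o$, we conclude that
\begin{equation}\label{eq_limit}
t^{-2v(s_j)}\|s_j\|^2(t\cdot z)\text{ converges locally uniformly in $z$ as }t\downarrow0,
\end{equation}
and that the limit is at least a positive constant times $\sum_k|P_j(x_k;u_k,z)|^2$.

\section{Extension of sections from fibers}\label{sec_ext}

We keep the notation of Section \ref{sec_theta}. The function $q$ and the spaces $\calh$ are those attached to $V$. Let $X'=T/\Lambda'\to X$ be an isogeny, and let $L'$ be a line bundle on $X'$ whose class is the pullback of $B$. We give $L'$ a metric of curvature $\omega$. Functions on $X$ and $X/Y$ are pulled back to $X'$ without change of notation. Let $Y'_p\subset X'$ be the fiber over $p\in X/Y$. It may be disconnected.

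For a small ball $D\subset U^\perp$, addition identifies $Y'_o\times D$ with a neighborhood of $Y'_o$. On this neighborhood $L'$ is the pullback of $L'|_{Y'_o}$. Indeed, by orthogonality, the canonical factor of automorphy of an element of $\Lambda'\cap U$ does not depend on $z$.

\begin{prop}\label{prop_graft}
Let $\tau'>0$ satisfy $\tau'm<1$. There is $\eta>0$ with the following property. For all $f\in\calh(\tau',\eta)$ and $\vartheta\in H^0(Y'_o,L')$, there are sections $\zeta_t\in H^0(X',L')$ such that
\[
\zeta_t(y,t\cdot z)\longrightarrow\vartheta(y)f(z)\qquad(t\downarrow0)
\]
uniformly on $Y'_o\times\{|z|\leq1\}$.
\end{prop}

\begin{proof}
Take a basis $(s_j)$ of $W$ adapted to $v$ and put
\[
q_t=\sum_jt^{-2v(s_j)}\|s_j\|^2 .
\]
The function $\log q_t$ is $m\omega$-psh. By \eqref{eq_span} and \eqref{eq_limit}, $q_t(t\cdot z)$ converges locally uniformly to a continuous function which is at least a positive constant times $q(z)$.

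Choose sections $e_1,\dots,e_n$ of a sufficiently ample Hermitian line bundle on $X/Y$ such that $e_i=z_i+O(|z|^{1+\max c_k})$, in a local holomorphic frame of norm $1$ at $o$. Put
\[
\gamma_t=\log\Big(1+\sum_it^{-2c_i}|e_i|^2\Big).
\]
This function is smooth and $C_0\omega$-psh for a constant $C_0>0$ independent of $t$. Moreover $\gamma_t(t\cdot z)\to\log(1+|z|^2)$ locally uniformly. Fix $\eta>0$ with $\tau'm+2\eta C_0<1$, and set
\[
\Phi_t=\tau'\log q_t+2\log(1+e^{\eta\gamma_t}),\qquad
\omega_t=(1-\tau'm)\,\omega+2\,\ddb\log(1+e^{\eta\gamma_t}).
\]
Then $\omega+\ddb\Phi_t\geq\omega_t$, and
\[
\omega_t\geq(1-\tau'm-2\eta C_0)\,\omega+\frac{2\eta^2e^{\eta\gamma_t}}{(1+e^{\eta\gamma_t})^2}\,i\partial\gamma_t\wedge\bar\partial\gamma_t .
\]
So $\omega_t$ is a K\"ahler form, and
\begin{equation}\label{eq_grad}
|\bar\partial\gamma_t|^2_{\omega_t}\,e^{-\Phi_t}\leq\frac1{2\eta^2}\,q_t^{-\tau'}e^{-\eta\gamma_t}.
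\end{equation}

Let $\chi$ be a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Fix $R\geq3$. For small $t$ define
\[
\tilde\zeta(y,t\cdot z)=\chi\big(\gamma_t(t\cdot z)-R\big)\,\vartheta(y)f(z)\qquad(y\in Y'_o,\ |z|^2\leq e^{R+2}).
\]
This vanishes near the boundary of its domain, so it extends by zero to a smooth section of $L'$ on $X'$. It equals $\vartheta f$ where $|z|\leq2$. Its derivative $\bar\partial\tilde\zeta=\chi'\,\vartheta f\,\bar\partial\gamma_t$ is supported where $1+|z|^2\geq e^{R-1}$.

Let $\zeta_{t,R}$ be the holomorphic section given by Theorem \ref{thm_L2} for $\tilde\zeta$, $\Phi_t$ and $\omega_t$. We restrict the left side of the estimate to the points $(y,t\cdot z)$ with $|z|\leq2$, where $\Phi_t$ is bounded independently of $t$. We bound the right side by \eqref{eq_grad}. In the variable $z$ both sides acquire the same Jacobian factor $t^{2A(v)}$. Thus
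\[
\limsup_{t\downarrow0}\int_{Y'_o\times\{|z|\leq2\}}\big|\zeta_{t,R}(y,t\cdot z)-\vartheta(y)f(z)\big|^2
\leq C\int_{1+|z|^2\geq e^{R-1}}|f|^2q^{-\tau'}(1+|z|^2)^{-\eta},
\]
with $C$ independent of $R$. The right side tends to $0$ as $R\to\infty$, because $f\in\calh(\tau',\eta)$. Put $\zeta_t=\zeta_{t,R(t)}$, where $R(t)\to\infty$ sufficiently slowly. We obtain convergence in $L^2$ on $|z|\leq2$, and hence uniform convergence on $|z|\leq1$.
\end{proof}

For two distinct fibers no rescaling of sections is needed.

\begin{prop}\label{prop_two}
Assume $\tau m<1$ and let $o\neq p\in X/Y$. Every $\vartheta\in H^0(Y'_o,L')$ extends to a section of $L'$ on $X'$ which vanishes on $Y'_p$.
\end{prop}

\begin{proof}
Lift $p$ to $a\in T$, and let $v_a(s)$ be the value of $v$ on $s(x;a+\cdot)$. The substitution $x\mapsto x+a$ is an automorphism of $F$, so $S_W(v_a)=S_W(v)=\sigma A$, where $A=A(v)$. Take a basis $(s_j)$ of $W$ adapted to $v$ and $v_a$, and put
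\[
\psi=\frac1\sigma\sum_j\log\|s_j\|^2 .
\]
This function is $\tau m\omega$-psh and descends to $X/Y$. It satisfies $\psi\leq2A\log\varrho+O(1)$ near $o$, and also near $p$ in the translated coordinates.

We claim that $e^{-(1-\ep)\psi}$ is integrable near $o$ for each $0<\ep<1$. Let $\fb_t$ be the product over $j$ of the ideals generated by the functions $t^{-v(s_j)}s_j(x_k;u_k,t\cdot z)$ of $z$. This is a holomorphic family of ideals, and $\fb_0$ is a basis ideal of $V$ by \eqref{eq_span}. Proposition \ref{prop_linear} and semicontinuity give $\lct_0(\fb_t)>(1-\ep)/\sigma$ for small $t$. The germs $\fb_t$ with $t\neq0$ are all isomorphic, so the same holds for $\fb_1$. Since $\|s_j\|^2$ dominates $\sum_k|s_j(x_k;u_k,z)|^2$ near $o$, the claim follows.

Let $\gamma$ be a quasi-psh function on $X/Y$ which is smooth outside $\{o,p\}$ and equals $\log|z|^2$ in local coordinates at each of these two points. Put $\Psi=(1-\ep)\psi+\ep A\gamma$. For small $\ep$ we have $\omega+\ddb\Psi\geq\frac12(1-\tau m)\,\omega$. The function $e^{-\Psi}$ is locally integrable over a punctured neighborhood of $o$. By \eqref{eq_nonint}, it is integrable near no point of $Y'_o\cup Y'_p$.

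Apply Theorem \ref{thm_L2} to $\chi(z)\vartheta(y)$, where $\chi$ is a cutoff function with small support which equals $1$ near $0$. The resulting holomorphic section agrees with $\chi\vartheta$ on $Y'_o\cup Y'_p$.
\end{proof}

\section{Proof of Theorems \ref{main_thm} and \ref{thm_bpf}}\label{sec_proof}

We first combine the preceding sections into a statement whose hypothesis involves only the volume.

\begin{thm}\label{thm_quot}
Let $B$ be an ample $\Q$-divisor class on an abelian variety $X$ of dimension $g\geq1$.
\begin{enumerate}
\item If $(B^g)>(g+1)^g$, there is an abelian subvariety $Y\subsetneq X$ such that $\cali_{Y+p}\,\cali_{Y+q}\langle B\rangle$ is IT(0) for all $p,q\in X$.
\item If $(B^g)>g^g$, there is an abelian subvariety $Y\subsetneq X$ such that $\cali_Y\langle B\rangle$ is IT(0).
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lem_count} we can choose $m$ so that $\tau m<1$ in case (1), and $\frac g{g+1}\tau m<1$ in case (2). Let $Y$ be given by Lemma \ref{lem_alg}. Let $X'\to X$ be the isogeny $\mu_b$, and let $L'$ be as in the definition of IT(0).

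The ample line bundle $L'$ has no higher cohomology on $X'$, on the fibers of $X'\to X/Y$, or on their first infinitesimal neighborhoods. So it suffices to show that $H^0(X',L')$ surjects onto the sections over the subscheme in question. Since $L'$ is arbitrary in its class, we may translate so that $p=o$.

If $Y+p\neq Y+q$, surjectivity follows from Proposition \ref{prop_two}, applied once for each of the two fibers.

In the remaining cases we need the surjectivity of
\[
r_k:H^0(X',L')\longrightarrow H^0(Y'_o,L')\otimes\C[z]/\fm^k,
\]
with $k=2$ in (1) and $k=1$ in (2). Put $\tau'=\tau$ in (1) and $\tau'=\frac n{n+1}\tau$ in (2). As $n\leq g$, we have $\tau'm<1$ in both cases. Take $\eta$ from Proposition \ref{prop_graft}. By Propositions \ref{prop_jets} and \ref{prop_model}, the target of $r_k$ has a basis consisting of classes of products $\vartheta f$ with $f\in\calh(\tau',\eta)$.

Let $\delta_t$ be the automorphism of the target induced by $z\mapsto t\cdot z$. By Proposition \ref{prop_graft}, each element of this basis is the limit, as $t\downarrow0$, of elements in the image of $\delta_t\circ r_k$. Hence $\delta_t\circ r_k$ is surjective for small $t$, and so is $r_k$.
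\end{proof}

In the next two proofs all sheaves are twisted by $\langle B\rangle$.

\begin{proof}[Proof of Theorem \ref{main_thm}]
We use induction on $\dim X$, the case of a point being trivial. Take $Y$ as in Theorem \ref{thm_quot} (1). After a translation we may assume $p\in Y$. The hypothesis of the theorem passes to $(Y,B|_Y)$. So $\cali_{p/Y}\cali_{p'/Y}$ is IT(0) for all $p'\in Y$. The sheaf $\cali_{p/Y}$ is IT(0) too, since it contains $\cali_{p/Y}^2$ with quotient of finite length. The same holds on each translate of $Y$. Recall also that $\cali_Y/\cali_Y^2\simeq\calo_Y^{\oplus n}$, where $n$ is the codimension of $Y$.

If $q\notin Y$, then $\cali_p\cali_q$ contains $\cali_Y\cali_{Y+q}$ with quotient $\cali_{p/Y}\oplus\cali_{q/Y+q}$.

If $q\in Y$ and $q\neq p$, the filtration $\cali_Y^2\subset\cali_Y\subset\cali_p\cali_q$ has quotients $\calo_Y^{\oplus n}$ and $\cali_{p/Y}\cali_{q/Y}$.

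If $q=p$, the filtration $\cali_Y^2\subset\cali_p\cali_Y\subset\cali_p^2$ has quotients $\cali_{p/Y}^{\oplus n}$ and $\cali_{p/Y}^2$.

In each case $\cali_p\cali_q$ is a successive extension of IT(0) sheaves, and hence is IT(0).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bpf}]
We show by induction on $\dim X$ that $\cali_o$ is IT(0). Take $Y$ as in Theorem \ref{thm_quot} (2). In the exact sequence
\[
0\to\cali_Y\to\cali_o\to\cali_{o/Y}\to0,
\]
the left term is IT(0) by the choice of $Y$, and the right term is IT(0) by induction. Thus $\beta(l)<t$. For $t=1/(p+2)$, property $(N_p)$ follows from \cite[Theorem 1.1]{Ca}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_va}]
Theorem \ref{main_thm} gives $H^1(X,\cali_p\cali_q\otimes L)=0$ for all $p,q\in X$. So $|L|$ separates points and tangent vectors. The last assertion follows from $h^0(Z,L|_Z)=(L^d.Z)/d!$ and
\[
\frac{(d+1)^d}{d!}=\prod_{k=1}^d\Big(1+\frac1k\Big)^k<e^d.\qedhere
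\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_3}]
We have $(L^3)\geq66>4^3$, so the conditions are sufficient by Corollary \ref{cor_va}. They are necessary because an elliptic curve does not embed in $\mathbb P^1$ and an abelian surface does not embed in $\mathbb P^3$.
\end{proof}

\end{document}
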